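\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cMb}{\overline{\mathcal{M}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
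\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nota}[theorem]{Notation}

\title[Valued modules and Anderson modules]{Valued modules and diophantine approximation on Anderson modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\begin{abstract}
We prove an approximation theorem of Faltings type for finitely generated submodules of products of pure Anderson modules over global function fields. We deduce the Mordell--Lang conjecture of Denis for these submodules, in its necessarily corrected form, and the degeneracy of integral points.
\end{abstract}
\maketitle

\section{Introduction}
An Anderson module over a field $K$ of characteristic $p>0$ is a vector group $G=\mathbb{G}_a^g$ together with an endomorphism $\Phi$ such that
\begin{enumerate}[a.]
\item $\Phi$ is defined over $K$,
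\item $d\Phi-\theta$ is nilpotent, for a given $\theta\in K$.
\end{enumerate}
Throughout, $K$ is a global function field and $\theta$ is transcendental over $\Fp$. A subgroup of $G(\Kb)$ stable under $\Phi$ is a module over $\Fp[\Phi]$ and will be called a submodule. Drinfeld modules are the case where $g=1$ and $\Phi$ is not linear.

Denis \cite[Conjecture 2]{Den} proposed that submodules of finite rank meet subvarieties as in the Mordell--Lang conjecture. He raised the question for Anderson modules as well as for Drinfeld modules (see \cite[\S2.4]{GT2}). Scanlon \cite{Sca} settled the case of the torsion points of a Drinfeld module. Ghioca \cite{Gh1,Gh2} treated, under some hypotheses on the subvariety, Drinfeld modules which cannot be defined over a global field. Over a global field, Ghioca and Tucker \cite{GT2} treated finitely generated submodules of rank one in products of Drinfeld modules. More recently Binyamini, Novikov and Saettone \cite{BNS} brought the Pila--Zannier method into the subject, and Saettone \cite{Sae} proved the Manin--Mumford conjecture for pure uniformizable Anderson modules. Analogues of Siegel's theorem in dimension one are studied in \cite{GT1,CG}. These results concern either Drinfeld modules or torsion points. We are interested here in points of infinite order on arbitrary pure modules.

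\begin{definition}[Anderson \cite{And}]
Let $\tau$ be the map $y\mapsto y^p$ and $K\{\tau\}$ the ring of additive polynomials. The motive of $G$ is the left $K\{\tau\}$-module $M=\operatorname{Hom}(G,\mathbb{G}_a)$, on which a variable $T$ acts by $Tm=m\circ\Phi$. Put $\Mb=\Kb\otimes_KM$. We say that $G$ is pure of weight $w/c$ if $\Mb$ is finitely generated over $\Kb[T]$ and
$$\Mh=\Kb((1/T))\otimes_{K[T]}M$$
contains a $\Kb[[1/T]]$-lattice $\cL$ with $\tau^c\cL=T^w\cL$.
\end{definition}

Drinfeld modules and their tensor products are pure, and so are the tensor powers of the Carlitz module. Examples of Demangos \cite{Dem} and of \cite{BNS} show that one cannot expect only $\Phi$-stable subgroups to appear in the conjecture (cf. Remark \ref{examples}). The following class is large enough.

\begin{definition}\label{special}
Let $G$ be a product of pure modules $(G_i,\Phi_i)$ of weights $\omega_i$. Let $n_i\geq0$ be the least integers for which the numbers $\omega_i/p^{n_i}$ have the same $p$-adic valuation, and put $\Psi=(\Phi_i^{p^{n_i}})_i$. A connected closed subgroup of $G_{\Kb}$ is special if it is stable under $\Psi^{p^n}$ for some $n\geq0$.
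\end{definition}

If $G$ is pure, then $\Psi=\Phi$. We normalize the absolute values of $K$ so that the product formula holds, and write $h$ for the logarithmic height, with $h(0)=0$.

Our starting point is an idea of Onay \cite{Onay}, who regards a valued field as a valued module over the additive polynomials with coefficients in a trivially valued subfield. Outside the unit ball, the size of the image of an element depends only on its own size and on the degree of the operator. So the quotient by the unit ball is torsion free, and is a valued vector space over a skew field as soon as it is divisible. A sequence of points of growing height produces exactly this situation: after rescaling, every absolute value becomes trivial on $K$, and the poles of the sequence become vectors in such a space.

The paper is arranged as follows.

Section 2 is about motives. We describe how derivatives act on them, and we show that the ring generated by the Frobenius elements at infinity contains a power of $T$ (Proposition \ref{ring}). The representation involved is the one introduced by Yu \cite{Yu} for Drinfeld modules. In that case its image was determined by Zywina \cite{Zyw}, following Pink \cite{Pink}. We need no such open image theorem.

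In Section 3 we study polynomials in valued modules. At a place where the points have poles, we conjugate the poles by the Galois group, in the spirit of Lang's approach to torsion points \cite{Lang}. At a place where the points are bounded, we differentiate and construct an auxiliary polynomial; the use of derivatives in approximation over function fields goes back to Kolchin and Osgood (see \cite{Osg}). This gives our main theorem, an analogue of the approximation theorem of Faltings \cite{Fal} for abelian varieties.

\begin{theorem}\label{main}
Let $G$ be a product of pure Anderson modules over $K$ and $\Gamma\subseteq G(K)$ a finitely generated submodule. Let $P$ be a non constant polynomial on $G$ over $K$, $v$ a place of $K$ and $\varepsilon>0$. Then the points $x\in\Gamma$ such that
$$|P(x)|_v\leq e^{-\varepsilon h(P(x))}$$
lie in a finite union of translates of proper special subgroups.
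\end{theorem}

It has the following consequence.

\begin{theorem}[Mordell--Lang]\label{ML}
Let $G$ be a product of pure Anderson modules over $K$, $\Gamma\subseteq G(\Kb)$ a finitely generated submodule and $X\subseteq G_{\Kb}$ a closed subvariety. Then $X\cap\Gamma$ is covered by finitely many translates of special subgroups, each of them contained in $X$.
\end{theorem}

We also obtain the degeneracy of integral points (Corollary \ref{integral}). No uniformizability or semisimplicity is assumed. We do not treat submodules of finite rank which are not finitely generated, nor modules which are not products of pure ones.

\section{Motives of pure modules}
We begin with notation and standard facts, for which we refer to \cite{And}. We replace $K$ by a finite extension whenever finitely many objects have to be defined over it.

\begin{nota}
Let $\F\subseteq\Kb$ be the algebraic closure of $\Fp$. We write $D=\Kb((\tau^{-1}))$ and $D^\circ=\F((\tau^{-1}))$ for the skew fields of twisted Laurent series, and $\Mh_K=K((1/T))\otimes_{K[T]}M$. Put $\theta_n=\theta^{p^n}$. A superscript $(n)$ on a function of $T$ or on a matrix means that its coefficients are raised to the power $p^n$.
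\end{nota}

\begin{definition}
An Anderson module is balanced if it is a product of pure modules whose weights have the same $p$-adic valuation.
\end{definition}

Until the proof of Theorem \ref{main}, $G$ is balanced, so that $\Psi=\Phi$. The module $M$ is free over $K\{\tau\}$ on the coordinates $X_1,\dots,X_g$ of $G$. It is also free over $K[T]$, say on the column $m=(m_1,\dots,m_r)$. We have $\tau m=\Theta m$ with $\det\Theta\in K^\times(T-\theta)^g$. Hence $\tau$ is bijective on $\Mh$, and weights are positive. We group the factors of $G$ by weight, and write $\Mh=\bigoplus\Mh_i$ and $\cL=\bigoplus\cL_i$, where $\tau^c\cL_i=T^{w_i}\cL_i$ with a common $c$. Replacing $\Phi$ by $\Phi^{p^n}$ and $\theta$ by $\theta_n$ gives a balanced module with the same $\Mh$ and the same special subgroups.

\begin{lem}\label{hat}
The space $\Mh$ is a left $D$-vector space with basis $X_1,\dots,X_g$, and its topology as such is the $1/T$-adic topology.
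\end{lem}
\begin{proof}
Since $\tau^{-c}\cL=\bigoplus T^{-w_i}\cL_i$, series in $\tau^{-1}$ converge on $\Mh$, and $\cL$ is finitely generated over $\Kb[[\tau^{-c}]]$. So $\Mh$ has finite dimension over $D$ and the topologies agree. The subspace $D\Mb$ is closed and stable under the injective $D$-linear map $T$, hence under $T^{-1}$. It contains the dense set $\Mb[1/T]$, so it equals $\Mh$.

Suppose that $\sum d_iX_i=0$ is a non trivial relation over $D$. The polynomial parts of the expressions $\tau^n\sum d_iX_i$ are elements of $\Mb$ of unbounded degree in $\tau$, and they lie in a fixed lattice. This is impossible, because a lattice meets $\Mb$ in a space of finite dimension over $\Kb$.
\end{proof}

\begin{lem}\label{sub}
Let $N\subseteq\Mb$ be a $\Kb\{\tau\}$-submodule, stable under $T$, such that $\Mb/N$ is torsion free over $\Kb\{\tau\}$. Then $N$ and $\Mb/N$ are motives of balanced modules, namely a quotient of $G$ and its kernel.
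\end{lem}
\begin{proof}
Both modules are free over $\Kb\{\tau\}$, so $N$ is a direct summand and $N=\Mb\cap DN$. Also $T-\theta$ is nilpotent on their reductions modulo $\tau$. The space $DN$ is closed and stable under $T^{\pm1}$, so it is a $\Kb((1/T))$-subspace stable under $\tau$. By the Dieudonn\'e--Manin classification it is the sum of its intersections with the $\Mh_i$, and these intersections and the corresponding quotients are pure of weight $w_i/c$. Intersecting with $\Mb$ gives the result.
\end{proof}

\subsection{Poles and derivatives}
Let $\Lambda$ be obtained from $K[T]$ by inverting all the $T-\theta_n$ with $n\geq0$, and $\Lambda_1$ by inverting those with $n\geq1$. The $\theta_n$ are pairwise distinct. Put
$$\cM=\Lambda M\subseteq\Mh_K,\qquad \cMb=\Kb\otimes_K\cM .$$
These modules do not change when $\Phi$ is replaced by $\Phi^{p^n}$. Elements with a simple pole at $\theta$ correspond to the quasi-periodic extensions of \cite{BP}.

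We have $\tau^nm=\Theta^{(n-1)}\cdots\Theta\,m$, and the determinant of this matrix vanishes only at $\theta_0,\dots,\theta_{n-1}$. So $\tau^nm$ is a $\Lambda$-basis of $\cM$. For $n\geq1$ it is a $\Lambda_1$-basis of the $K$-span $K\tau\cM$ of $\tau\cM$.

\begin{lem}\label{basis}
The module $\cM$ is free over $K\{\tau\}$ on the $X_i$ and the $(T-\theta)^{-a}m_b$, for $a\geq1$ and $1\leq b\leq r$. The $K$-span of this basis has a basis $(z_{a,b})$ such that
$$z_{a,b}\equiv(T-\theta)^{-a}\tau m_b\pmod{K\tau\cM},$$
with equality for large $a$. It is again a basis of $\cM$ over $K\{\tau\}$.
\end{lem}
\begin{proof}
The quotient $\cM/M$ is the direct sum of the spaces of principal parts at the $\theta_n$. Since $\tau^nm$ is a local basis at $\theta_n$, the $n$-th summand has the $K$-basis
$$(T-\theta_n)^{-a}\tau^nm_b=\tau^n\big((T-\theta)^{-a}m_b\big).$$
This proves the first assertion. So the $K$-span in question maps isomorphically onto $\cM/K\tau\cM\simeq(\Lambda/\Lambda_1)^r$, which has the basis $(T-\theta)^{-a}\tau m_b$. For $a$ larger than the degrees of the entries of $\Theta$, these elements already lie in the span.
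\end{proof}

Fix a separating element $s$ of $K$ and let $\partial^k$ be the Hasse derivatives with respect to $s$. They act coefficientwise on $K((1/T))$ and preserve $\Lambda$ and $\Lambda_1$. We define them on $\Mh_K$ by
\begin{equation}\label{der}
\partial^k\Big(\sum_bF_b\,\tau^nm_b\Big)=\sum_b(\partial^kF_b)\,\tau^nm_b\qquad(p^n>k).
\end{equation}
This does not depend on $n$, because $\Theta^{(n)}$ is killed by $\partial^i$ for $0<i<p^n$. Let $\nu\geq1$ be least with $\partial^\nu\theta\neq0$.

\begin{lem}\label{derivatives}
\begin{enumerate}[1.]
\item For $z\in\cM$ there is $C$ such that, for all $\ell\geq2$ and $k\leq\ell$, the element $\partial^kz$ is a $K$-linear combination of the $\tau^iz_{a,b}$ with $p^i\leq\ell^C$ and $a\leq C\ell$.
\item Let $j\geq1$. Modulo $K\tau\cM$ and the span of the $z_{a',b'}$ with $a'<a+j$, we have $\partial^kz_{a,b}\equiv0$ for $k<\nu j$, and
$$\partial^{\nu j}z_{a,b}\equiv\binom{a+j-1}{j}(\partial^\nu\theta)^j\,z_{a+j,b}.$$
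\end{enumerate}
\end{lem}
\begin{proof}
1. Choose $n=O(\log\ell)$ with $p^n>\ell$, such that the poles of $z$ are among $\theta_0,\dots,\theta_{n-1}$. The entries of $\Theta^{(n-1)}\cdots\Theta$ and of its inverse have degree $O(n)$, and poles of order at most $g$ at these points. The operator $\partial^k$ does not raise the degree of a rational function, and raises the order of a pole by at most $k$. So the coordinates of $\partial^kz$ in the basis $m$ have degree $O(n)$ and poles of order $O(\ell)$. Subtract a suitable combination of the $\tau^i((T-\theta)^{-a}m_b)$ with $i<n$ and $a=O(\ell)$. What remains is an element of $M$ of degree $O(n)$ in $T$, hence of degree $O(n)$ in $\tau$. Finally, the $X_i$ and the $(T-\theta)^{-a}m_b$ are combinations of the $z_{a',b'}$ with $a'\leq a+O(1)$.

2. By \eqref{der}, the module $K\tau\cM$ is stable under the derivatives and under $\Lambda_1$, and Leibniz's rule holds. It remains to apply this rule to $(T-\theta)^{-a}\tau m_b$, using
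$$\sum_k\epsilon^k\partial^k(T-\theta)^{-a}=\sum_j\binom{a+j-1}{j}\Big(\sum_{k\geq\nu}\epsilon^k\partial^k\theta\Big)^j(T-\theta)^{-a-j}.\qedhere$$
\end{proof}

\subsection{Frobenius elements}
Let $B_i\subseteq\Mh_i$ be the kernel of $\tau^c-T^{w_i}$, and $B=\bigoplus B_i$. By Lang's theorem on the equation $Y^{(c)}\Theta'=Y$, the lattice $\cL_i$ has a basis contained in $B_i$. Put $\Mh^\circ=\F((1/T))B$. A topological $\F$-basis of $\Mh^\circ$ is a topological $\Kb$-basis of $\Mh$. Hence $\Mh=D\otimes_{D^\circ}\Mh^\circ$.

\begin{definition}
A $D$-subspace of $\Mh$ is horizontal if it is spanned by its intersection with $\Mh^\circ$.
\end{definition}

Any intersection of horizontal subspaces is horizontal. Let $\cA$ be the ring of $\F((1/T))$-linear endomorphisms of $\Mh^\circ$ which commute with $\tau$. Its elements are determined by their action on $B$, so it is an algebra of finite dimension over $\Fp((1/T))$. We extend them $D$-linearly to $\Mh$.

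The group $\Aut(\Kb/K)$ acts on $\Mh$ through the coefficients, and preserves $B$. For a finite extension $K'$ of $K$, let $\cW_{K'}$ be the group of those $\sigma\in\Aut(\Kb/K')$ which act on $\F$ as an integral power $\tau^{\deg\sigma}$. Let $\cG_{K'}$ be its subgroup of degree $0$. The formula
$$\varrho(\sigma)=\tau^{\deg\sigma}\sigma^{-1}\quad\text{on }\Mh^\circ$$
defines an anti-homomorphism $\cW_K\to\cA^\times$, continuous on the compact group $\cG_K$.

\begin{lem}\label{frob}
For all but finitely many primes $\fp$ of $\Fp[T]$ there are $\sigma\in\cW_{K'}$ of degree $n>0$ and a monic polynomial $f_\fp(T,X)\in\Fp[T][X]$ such that, with $\pi_\fp=\varrho(\sigma)$,
\begin{enumerate}[1.]
\item $f_\fp(T,\pi_\fp)=0$,
\item $f_\fp(T,0)$ is a non zero constant times a power of $\fp$,
\item every root of $f_\fp$ has absolute value $|T|^{n\omega}$ at infinity, for some weight $\omega$ of $G$.
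\end{enumerate}
\end{lem}
\begin{proof}
We may treat the pure factors separately, with the same $\sigma$. Choose a basis $l$ of $\cL$ inside $\Mb[1/T]$ and write $T^{-w}\tau^cl=\Theta'l$. The matrix $\Theta'\in GL_r(\Kb[[1/T]])$, the matrix expressing $l$ in terms of $m$, and their inverses have entries in $\Kb(T)$. So their Laurent coefficients are integral at every place $\mathfrak{P}$ of $\Kb$, except those above a finite set of places of $K$. A basis $Yl$ of $\cL$ contained in $B$ satisfies $Y^{(c)}\Theta'=Y$. Reading this equation coefficient by coefficient, we see that $Y$ is integral at $\mathfrak{P}$ and that the determinant of its constant term is a unit. Hence reducing the coordinates in the basis $m$ gives an isomorphism $\Mh^\circ\to\F((1/T))^r$.

Take $\mathfrak{P}$ with $\fp(\theta)\equiv0$, let $p^n$ be the size of the residue field of $K'$, and let $\sigma$ be a Frobenius element at $\mathfrak{P}$. The matrix of $\varrho(\sigma)$ is then the reduction of $\Theta^{(n-1)}\cdots\Theta$. Let $f_\fp$ be its characteristic polynomial. Its coefficients lie in $\F[T]$, and in $\Fp[T]$ because $\varrho(\sigma)$ commutes with $\tau$. The form of $\det\Theta$ gives 2. Finally $T^{-wn}\varrho(\sigma)^c$ acts on $B$ as $\sigma^{-c}$, which belongs to a compact group. This gives 3.
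\end{proof}

\begin{proposition}\label{ring}
Let $\cD_{K'}$ be the closed subring of $\cA$ generated by $\varrho(\cW_{K'})$. Then
\begin{enumerate}[1.]
\item $T^{p^n}\in\cD_{K'}$ for some $n$,
\item $\sum_{\sigma\in\cG_{K'}}(\varrho(\sigma)-1)\cD_{K'}=\cD_{K'}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\cD=\cD_{K'}$. For $\pi=\pi_\fp$ we have $\pi^{-n}\to0$, so $\cD$ contains the local field $\Fp((\pi^{-1}))$. Being locally compact, $\cD$ has finite dimension over this field on either side. So it is artinian and its one-sided ideals are closed.

Let $\cB$ be the $\Fp((1/T))$-algebra generated by $\cD$, let $\overline\cB$ be its quotient by the radical, and let $\overline\cD$ be the image of $\cD$. A nilpotent ideal of $\overline\cD$ generates a nilpotent ideal of $\overline\cB$. Hence $\overline\cD$ is semisimple, and its center is central in $\overline\cB$. Let $e\overline\cD$ be a simple factor, with unit $e$. It is a matrix ring over a non discrete locally compact division ring. So its center $Z$ is a local field \cite[Ch.~I, \S4]{Weil}, and $e\overline\cB$ has finite dimension over $Z$. The central subalgebra $Z[eT]$ of $e\overline\cB$ is a product of fields.

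Let $T_1\in\overline Z$ be the image of $eT$ under a $Z$-homomorphism $Z[eT]\to\overline Z$. By continuity $|T_1|>1$. Let $\alpha_\fp\in\overline Z$ be an eigenvalue of $e\pi_\fp$ in the central simple $Z$-algebra $e\overline\cD$. For each field factor $Z'$ of $Z[eT]$, the simple algebra $e\overline\cD\otimes_ZZ'$ embeds in the corresponding factor of $\overline\cB$. Therefore
\begin{equation}\label{eigen}
f_\fp(T_1,\alpha_\fp)=0 .
\end{equation}
By Lemma \ref{frob}, $\alpha_\fp$ is algebraic over $\Fp(T_1)$ and transcendental over $\Fp$. Moreover,
\begin{itemize}
\item[$(*)$] at every zero of $\alpha_\fp$, the function $T_1$ is finite and its value is a root of $\fp$.
\end{itemize}

1. Let $T_2$ come from a second homomorphism. It satisfies \eqref{eigen} with the same $\alpha_\fp$. So $R(T_1,T_2)=0$ for some irreducible $R\in\Fp[X,Y]$. By $(*)$, almost every prime $\fp$ has two roots $t_1,t_2$ with $R(t_1,t_2)=0$. If $\deg\fp=d$, one of these roots is the $p^i$-th power of the other, for some $0\leq i\leq d/2$. Thus, for large $d$, every prime of degree $d$ divides one of the polynomials
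$$R(X,X^{p^i}),\quad R(X^{p^i},X)\qquad(0\leq i\leq d/2).$$
Their degrees add up to $O(p^{d/2})$, so one of them is zero. Hence $T_2=T_1^{p^i}$ for some $i\in\mathbb{Z}$. By \eqref{eigen} and Lemma \ref{frob}, $|T_1|^{\omega_1}=|T_2|^{\omega_2}$ for two weights $\omega_1,\omega_2$ of $G$. Since $G$ is balanced, $i=0$.

So $Z[eT]$ is a purely inseparable extension of $Z$. This holds for every $e$, so the image of $T^{p^n}$ lies in $\overline\cD$ for some $n$. Choose $y\in\cD$ with $y-T^{p^n}$ nilpotent. As $T$ is central, $y^{p^{n'}}=T^{p^{n+n'}}$ for large $n'$.

2. This right ideal is closed, and it is two-sided because $\cG_{K'}$ is normal in $\cW_{K'}$. If it is proper, it vanishes in some $e\overline\cD$. There the image of $\varrho(\sigma)$ depends only on $\deg\sigma$. For distinct primes $\fp,\fp'$ we can then choose $\alpha_\fp$ and $\alpha_{\fp'}$ with a common positive power. They have a common zero, which contradicts $(*)$.
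\end{proof}

\begin{corr}\label{stable}
The smallest horizontal subspace $\cN$ containing a given subset of $\cMb$ is stable under $\cD_{K'}$ for all sufficiently large $K'$.
\end{corr}
\begin{proof}
By dimension we may assume that the subset is finite, hence defined over $K'$. By minimality $\cN$ is stable under $\Aut(\Kb/K')$. The closed subspace $\cN\cap\Mh^\circ$ is stable under this group and under $\tau^{\pm1}$, hence under $\cD_{K'}$.
\end{proof}

\section{Valued modules}
We now turn to the situation considered in \cite{Onay}. Let $\KK\supseteq\Kb$ be an algebraically closed, spherically complete field with an absolute value onto $\mathbb{R}_{\geq0}$ which is trivial on $\Kb$. Let $V$ be the quotient of $\KK$ by its closed unit ball, normed by $\|y\|=\log^+|y|$. We call the class of $y$ in $V$ its \emph{polar part}. The group $V$ is complete, by spherical completeness. The map $\tau$ is bijective on $V$ and multiplies the norm by $p$, while the elements of $\Kb^\times$ preserve the norm. So $V$ is a left $D$-vector space, and
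$$\|d\eta\|=p^{\deg d}\|\eta\|\qquad(d\in D^\times,\ \eta\in V).$$

\subsection{Horizontal maps}
Fix a perfect subfield $\cC\subseteq\KK$ which contains $\F$ and has residue field $\F$. Let $V^\circ$ be the closure of its image in $V$. It is a $D^\circ$-subspace.

\begin{lem}\label{tensor}
Let $L\supseteq\Kb$ be a trivially valued subfield of $\KK$. Then $L\otimes_\F\cC$ embeds in $\KK$. For every $\F$-linear map $\lambda:L\to L$, the map $\lambda\otimes1$ does not increase absolute values. It induces a continuous map $\tilde\lambda$ on the closure of the image of $L\otimes_\F\cC$ in $V$, and
$$\tilde\lambda\Big(\sum_jc_j\tau^j\eta\Big)=\sum_j\lambda(c_j)\tau^j\eta\qquad(\eta\in V^\circ).$$
\end{lem}
\begin{proof}
Every $\F$-subspace of $\cC$ of finite dimension has a basis $(y_i)$ with distinct absolute values. For $c_i\in L$ we have $|\sum c_iy_i|=\max\{|y_i|:c_i\neq0\}$. Everything follows from this.
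\end{proof}

\begin{definition}
A $D$-linear map $\xi:\Mh\to V$ is horizontal if $\xi(\Mh^\circ)\subseteq V^\circ$.
\end{definition}

If $\xi$ is horizontal, so is $\xi\circ y$ for every $y\in\cA$.

\begin{proposition}\label{kernel}
Let $\xi$ be horizontal and $N=\Mb\cap\ker\xi$.
\begin{enumerate}[1.]
\item The subspace $\ker\xi$ is horizontal.
\item After replacing $\Phi$ by $\Phi^{p^n}$ for any large $n$, the module $N$ is stable under $T$, and $\cMb\cap\ker\xi=\Lambda N$.
\item Let $z\in\cMb$. If $\xi(\varrho(\sigma)z)=\xi(z)$ for all $\sigma$ in an open subgroup of $\cG_K$, then $\xi(z)=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Apply Lemma \ref{tensor} to all linear forms $\Kb\to\F$. It shows that elements of $V^\circ$ which are independent over $D^\circ$ remain independent over $D$.

2. Let $\cN$ be the smallest horizontal subspace containing $\cMb\cap\ker\xi$. By 1, $\cN\subseteq\ker\xi$. By Corollary \ref{stable} and Proposition \ref{ring}, $\cN$ is stable under $T^{p^n}$. After the replacement it is stable under $T^{\pm1}$ and closed, so it is a $\Kb((1/T))$-subspace. Thus $\cMb\cap\ker\xi=\cMb\cap\cN=\Lambda(\Mb\cap\cN)=\Lambda N$.

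3. Let $\cN$ be the smallest horizontal subspace containing $z$. Take $K'$ so large that $\cN$ is stable under $\cD_{K'}$ and that $\cG_{K'}$ lies in the given subgroup. For $\sigma\in\cG_{K'}$, the kernel of $\xi\circ(\varrho(\sigma)-1)$ is horizontal and contains $z$, so it contains $\cN$. By Proposition \ref{ring}, $z\in\sum_\sigma(\varrho(\sigma)-1)\cN$. Hence $\xi(z)=0$.
\end{proof}

The next theorem says that horizontal polar parts which satisfy no additive relation satisfy no polynomial relation.

\begin{theorem}\label{unbounded}
Let $\xi$ be horizontal and let $z_1,\dots,z_n\in\cMb$ be such that the $\xi(z_i)$ are linearly independent over $\Kb\{\tau\}$. Let $Y\in\KK^n$ lift $\eta=(\xi(z_i))_i$, and let $L$ be a trivially valued subfield of $\KK$. Then $|P(Y)|>1$ for every non constant $P\in L[X_1,\dots,X_n]$, provided that $L\supseteq\Kb$.
\end{theorem}
\begin{proof}
We may take $L$ maximal. It is then algebraically closed and maps onto the residue field of $\KK$. Write $P(Y+X)=\sum_\alpha P_\alpha(Y)X^\alpha$. Restricting to a general line and using the Newton polygon, we see that $P$ has a zero at distance at most $R$ from $Y$ if and only if
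\begin{equation}\label{newton}
|P(Y)|\leq\max_{\alpha\neq0}|P_\alpha(Y)|R^{|\alpha|}.
\end{equation}
Say that $P$ \emph{vanishes at} $\eta$ if it has a zero which lifts $\eta$. This is \eqref{newton} for $R=1$, or equivalently for all $R>1$. The non zero coefficients of top degree of $P$ have absolute value $1$. So $|P(Y)|\leq1$ implies that $P$ vanishes at $\eta$.

Suppose that some non constant $P$ vanishes at $\eta$. Keeping the $z_i$ fixed, choose such a pair $(\xi,P)$ with $\deg P$ minimal, and choose $Y$ with $P(Y)=0$.

\smallskip\noindent
{\it Claim.} There are horizontal maps $\xi'$ such that $\eta'=(\xi'(z_i))_i$ is arbitrarily small, its entries are independent over $\Kb\{\tau\}$, and $P$ vanishes at $\eta+\eta'$.

\smallskip\noindent
{\it Proof of the Claim.} The coefficients of $P$ generate a finitely generated field. So every $\sigma$ in some open subgroup of $\cG_K$ fixes the $z_i$ and extends to an automorphism of $L$ which fixes $P$. Then $\sigma\otimes1$ is an isometry of the ring $L\otimes_\F\cC$. Approximate $\eta$ by tuples from this ring and use \eqref{newton} with $R>1$. It follows that $P$ vanishes at $\tilde\sigma\eta$. Write $z_i=\sum d_jb_j$ with $d_j\in D$ and $b_j\in\Mh^\circ$. Since $z_i=\sum\sigma(d_j)\sigma(b_j)$, we have $\varrho(\sigma)z_i=\sum\sigma(d_j)b_j$, and so $\tilde\sigma\xi(z_i)=\xi(\varrho(\sigma)z_i)$. Put $\xi'=\xi\circ(\varrho(\sigma)-1)$. Then $P$ vanishes at $\eta+\eta'$, and $\eta'\to0$ as $\sigma\to1$.

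It remains to secure independence. For a non zero $z\in\sum\Kb\{\tau\}z_i$, consider the closed set of $\sigma\in\cG_K$ with $\xi(\varrho(\sigma)z)=\xi(z)$. If it had an interior point $\sigma_0$, Proposition \ref{kernel}.3 applied to $\xi\circ\varrho(\sigma_0)$ would give $\xi(z)=\xi(\varrho(\sigma_0)z)=0$, which is false. There are countably many $z$. By Baire's theorem, some $\sigma$ arbitrarily close to $1$ avoid all these sets. This proves the Claim.

\smallskip
Let $\gamma$ be a coefficient $P_\alpha(Y)$ of largest absolute value, and suppose that $|\gamma|>1$. Write
$$P(Y+X)=\gamma\,\big(P^0(X)+P^1(X)\big),$$
where $0\neq P^0\in L[X]$ and the coefficients of $P^1$ have absolute value less than $1$. Then $P^0(0)=0$ and $\deg P^0<\deg P$. By the Claim there is a lift $Y'$ of $\eta'$ with $P(Y+Y')=0$. If $\eta'$ is small enough, then $|P^0(Y')|=|P^1(Y')|\leq1$. So $P^0$ vanishes at $\eta'$, contrary to minimality.

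Therefore $|P_\alpha(Y)|\leq1$ for all $\alpha$. By minimality again, $P_\alpha$ is a constant polynomial for every $\alpha\neq0$. This means that $P-P(0)$ is additive. So the $\xi(z_i)$ satisfy a non trivial relation over $L\{\tau\}$. Applying $\tilde\lambda$ for a suitable $\Kb$-linear form $\lambda:L\to\Kb$, we get one over $\Kb\{\tau\}$. This is a contradiction.
\end{proof}

\subsection{Points of infinite height}
We fix a non principal ultrafilter on $\mathbb{N}$ and denote ultrapowers by a star. Let $H=(H_n)_n$ be an infinite power of $p$. We write $O(H)$ for a quantity bounded by a standard multiple of $H$, and $o(H)$ for one which is smaller than every positive standard multiple. Let $S$ be a finite non empty set of places of $K$, each with a chosen extension to $\Kb$.

For $v\in S$, let $\KK_v$ be the ring of sequences $(y_n)$ in $\Kb$ for which $|y_n|_v^{1/H_n}$ is bounded, modulo those for which its ultralimit is $0$. With this ultralimit as absolute value, $\KK_v$ is algebraically closed, and it is spherically complete by countable saturation. The absolute value is trivial on the diagonal copy of $\Kb$. The subfield
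$$\cC_v=\{(y^{H_n})_n: y\in\Kb\}$$
is isometric to $(\Kb,|\cdot|_v)$, so it is perfect with residue field $\F$. Thus the preceding subsection applies to $\KK_v$ and $\cC_v$. We write $V_v$ and $V_v^\circ$ for the corresponding spaces.

\begin{nota}
Let $K_0\subseteq K^*$ be the field of elements of height $o(H)$. Let $\cO$ be the $K_0$-algebra of those $y\in K^*$ for which $h(y)=O(H)$ and the places outside $S$ contribute $o(H)$ to $h(y)$. For $y\in\cO$, let $|y|_{v,H}$ be its absolute value in $\KK_v$, and put $\|y\|=\max_{v\in S}\log^+|y|_{v,H}$. Put $W=\cO/K_0$.
\end{nota}

Each $|\cdot|_{v,H}$ is trivial on $K_0$. Taking polar parts embeds $W$ isometrically in $\prod_{v\in S}V_v$, and $W$ is complete by countable saturation. The product formula gives
\begin{equation}\label{liouville}
-\log|y|_{v,H}\leq|S|\cdot\|y\|\qquad(0\neq y\in\cO,\ v\in S).
\end{equation}
Expanding in a local parameter, one sees that $|\partial^ky|_v\leq C_{k,v}|y|_v$ at every place, and that $\log^+|\partial^ky|_v\leq(k+1)\log^+|y|_v$ at almost every place. Hence $\partial^k$ preserves $K_0$ and $\cO$, and
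\begin{equation}\label{small}
|\partial^ky|_{v,H}\leq|y|_{v,H}\qquad(y\in\cO,\ v\in S).
\end{equation}

\begin{definition}
A realization of $M$ is a $K\{\tau\}$-linear map $\xi:\Mh_K\to W$ for which there are $C,\kappa>0$ with $\|\xi(Fm_b)\|\leq Cp^{\kappa\deg F}$ whenever $F\in K[[1/T]]$.
\end{definition}

A realization commutes with the derivatives. Indeed, if $F=\sum c_jT^j$, then $\xi(F\tau^nm_b)=\sum c_j\xi(T^jm_b)^{p^n}$. For $k<p^n$ the operator $\partial^k$ acts on this sum only through the $c_j$, as in \eqref{der}.

\begin{proposition}\label{points}
Let $\Gamma\subseteq G(K)$ be a finitely generated submodule whose points are integral outside $S$. Let $x\in\Gamma^*$ with $h(x)=O(H)$. Let $\xi_v:\Mh\to V_v$ be the $D$-linear map which sends $\mu\in\Mb$ to the polar part of $\mu(x)$. Then each $\xi_v$ is horizontal, and $\xi=(\xi_v)_{v\in S}$ restricts to a realization of $M$.
\end{proposition}
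\begin{proof}
The map $\xi_v$ exists by Lemma \ref{hat}. We may treat the pure factors separately, so let $\tau^c\cL=T^w\cL$. Multiplying $\cL$ by a power of $T$, we may assume that $\Mh=\Mb+\cL$ and that the finite dimensional space $E=\Mb\cap T^w\cL$ contains the coordinates.

For $e\in E$ write $T^{-w}\tau^ce=e'+l$ with $e'\in\Mb$ and $l\in\cL$. Then $e'$ and $e''=T^wl$ belong to $E$, and $e(y)^{p^c}=e'(\Phi^wy)+e''(y)$ for $y\in G(\Kb)$. Let $h_E(y)$ be the height of the tuple of values at $y$ of a basis of $E$. Comparing absolute values place by place, we obtain
$$p^ch_E(y)\leq h_E(\Phi^wy)+O(1).$$
The group $\Gamma/\Phi^w\Gamma$ is finite. So there is an internal sequence with $x_0=x$ and $x_i=\Phi^w(x_{i+1})+\gamma_i$, where $x_i\in\Gamma^*$ and the $\gamma_i$ lie in a finite subset of $\Gamma$. The last inequality gives
\begin{equation}\label{descent}
h(x_i)\leq C(p^{-ci}H+1).
\end{equation}

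For standard $i$ and $\mu\in M$, the element $\mu(x_i)$ lies in $\cO$, and its polar parts are the $\xi_v(T^{-wi}\mu)$. So $\xi$ maps $M[1/T]$ into $W$. The required bound holds by Lemma \ref{hat}, and $\xi(\Mh_K)\subseteq W$ by completeness.

Let $b\in B$ and let $J\geq1$ be standard. Write $\tau^{cJ}b=U+l$ with $U\in\Mb$ and $l\in\cL$. Then $R=T^wU-\tau^cU=\tau^cl-T^wl$ belongs to $E$. We have $U(x_i)=U(x_{i+1})^{p^c}+R(x_{i+1})+U(\gamma_i)$, hence
$$U(x)=U(x_n)^{p^{cn}}+\sum_{i<n}\big(R(x_{i+1})+U(\gamma_i)\big)^{p^{ci}}.$$
Let $j$ be standard and take $n$ maximal with $p^{c(n+j)}\leq H$. By \eqref{descent} and Northcott's theorem, $x_n$ is standard. So the first term lies in $\cC_v$. Since $R\in E$, we have $\log^+|R(y)|_v\leq C_1h(y)+C_J$ with $C_1$ independent of $J$. By \eqref{descent}, the polar part of the sum has norm at most $C_2+C'_Jp^{-cj}$, with $C_2$ independent of $J$ and $j$.

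Let $j$ grow. The distance from $\xi_v(U)$ to $V_v^\circ$ is then at most $C_2$. As $\xi_v(\cL)$ is bounded, the distance from $\tau^{cJ}\xi_v(b)$ to $V_v^\circ$ is bounded independently of $J$. But it equals $p^{cJ}$ times the distance from $\xi_v(b)$ to $V_v^\circ$. So $\xi_v(b)\in V_v^\circ$.
\end{proof}

\subsection{Bounded elements}
Theorem \ref{unbounded} says nothing about elements without poles. We now show that such elements cannot come close to a hypersurface.

\begin{theorem}\label{bounded}
Let $\xi$ be a realization of the motive of a balanced module, and let $Z_{a,b}\in\cO$ lift $\xi(z_{a,b})$. Let $v\in S$. Suppose that the $Z_{a,b}$ are algebraically independent over $K_0$ and that $|Z_{a,b}|_{v,H}\leq1$ for all $a,b$. Then $|\cdot|_{v,H}$ is trivial on the polynomial ring $\cR=K_0[Z_{a,b}:a,b]$.
\end{theorem}
\begin{proof}
Write $|\cdot|$ for $|\cdot|_{v,H}$. The ring $\cR$ is stable under the derivatives, and $\mathfrak{q}=\{Q\in\cR:|Q|<1\}$ is a prime ideal. Suppose that it contains some $P\neq0$, and take $\deg P$ minimal. Then $P$ is not constant. Let $\delta_{a,b}$ be the partial derivative with respect to $Z_{a,b}$.

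\smallskip\noindent
{\it Step 1: some $\delta_{a,b}P$ is non zero.} For $y=\sum_{i<p}s^iy_i^p$ in $K^*$, the $y_i^p$ are $K$-linear combinations of the $\partial^ky$ with $k<p$. In particular $K_0=\bigoplus_{i<p}s^iK_0^p$. If all the $\delta_{a,b}P$ were zero, we could write $P=\sum_{i<p}s^iQ_i^p$ with $Q_i\in\cR$ of smaller degree. By \eqref{small} the $Q_i$ would lie in $\mathfrak{q}$, contrary to minimality.

\smallskip\noindent
{\it Step 2: many independent small polynomials.} Choose $(a_0,b_0)$ with $\delta_{a_0,b_0}P\neq0$ and $a_0$ maximal. By minimality, $\delta_{a_0,b_0}P\notin\mathfrak{q}$. Let $q\geq a_0$ be a power of $p$ and put $P_j=\partial^{\nu qj}P$. By \eqref{small}, $|P_j|\leq|P|$. The chain rule gives
$$\delta_{a',b'}(\partial^kP)=\sum_{a,b}\sum_{i\leq k}\partial^{k-i}(\delta_{a,b}P)\cdot\delta_{a',b'}(\partial^iZ_{a,b}).$$
The last factor is the coefficient of $z_{a',b'}$ in $\partial^iz_{a,b}$ modulo $K\tau\cM$. By Lucas' theorem, $\binom{a_0+qj-1}{qj}\equiv1\pmod p$. So Lemma \ref{derivatives}.2 yields
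$$\delta_{a_0+qj',b_0}P_j=0\quad(j<j'),\qquad\delta_{a_0+qj,b_0}P_j=(\partial^\nu\theta)^{qj}\,\delta_{a_0,b_0}P .$$
Hence the differentials of the $P_j$ are linearly independent modulo $\mathfrak{q}$.

\smallskip\noindent
{\it Step 3: an auxiliary polynomial.} Let $\ell$ be a large standard integer. By Lemma \ref{derivatives}.1, the polynomials $P_1,\dots,P_\ell$ have degree at most $\Delta=\ell^C$. They lie in the subring $\cR_1$ generated by the $Z_{a,b}$ with $a$ below some bound, and the number $n$ of these variables is at most $C\ell$. Here $C$ is an integer independent of $\ell$. Let $\cR_2\subseteq\cR_1$ be generated by those variables with $a>\ell/2r$. Their number $n'$ is at least $n-\ell/2$.

By Step 2, $P_1,\dots,P_\ell$ are part of a regular system of parameters of the localization of $\cR_1$ at $\mathfrak{q}\cap\cR_1$. Let $I$ be the ideal which they generate there. Put $u=3\cdot4^C\ell\Delta$ and $d=\ell\Delta u$. We claim that $I$ contains a non zero $Q\in\cR_2$ of degree at most $d$.

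If not, consider the products $Q'P_1^{e_1}\cdots P_\ell^{e_\ell}$, where $0\leq e_j\leq u$ and $Q'$ is a monomial of $\cR_2$ of degree at most $d$. They are linearly independent over $K_0$, because the graded ring of $I$ is a polynomial ring in the $P_j$ over the quotient by $I$ \cite[Theorem 16.2]{Mat}. Their degrees are at most $2d$. So
$$(u+1)^\ell\binom{d+n'}{n'}\leq\binom{2d+n}{n}\leq2^n(d+1)^{\ell/2}\binom{d+n'}{n'}.$$
This gives $u^2\leq4^C(d+1)\leq2\cdot4^C\ell\Delta u$, which is false.

\smallskip\noindent
{\it Step 4.} Since $Q\in I$, we have $|Q|\leq|P|$. The variables of $\cR_2$ have norm $O(p^{-\kappa\ell/2r})$, by Lemma \ref{basis} and the definition of a realization. As $Q\neq0$, \eqref{liouville} gives
$$0<-\log|P|\leq|S|\cdot\|Q\|=O\big(d\,p^{-\kappa\ell/2r}\big).$$
But $d$ is a polynomial in $\ell$, so the right hand side tends to $0$. This is a contradiction.
\end{proof}

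\subsection{Approximation and Mordell--Lang theorems}
We put the two cases together, one place at a time.

\begin{theorem}\label{generic}
Let $G$ be balanced and $\Gamma\subseteq G(K)$ a finitely generated submodule. Let $x\in\Gamma^*$ lie in no standard translate of a proper special subgroup. Then, for every non constant polynomial $P$ on $G$ over $K$ and every place $v$, the height $h(P(x))$ is infinite and
$$\log|P(x)|_v\geq-o\big(h(P(x))\big).$$
\end{theorem}
\begin{proof}
We use induction on $g$, the case $g=0$ being empty. The statement is insensitive to finite extensions of $K$. The point $x$ is not standard, so $h(x)$ is infinite. Choose a power $H$ of $p$ with $h(x)\leq H\leq p\,h(x)$. Choose $S$ containing $v$ and the poles of the points of $\Gamma$.

\smallskip\noindent
{\it Step 1: a filtration.} Each place $v'$ of $\Kb$ above $S$ gives a horizontal map $\xi_{v'}$ by Proposition \ref{points}, hence a submodule $N_{v'}=\Mb\cap\ker\xi_{v'}$. The quotient $\Mb/N_{v'}$ embeds in a $D$-vector space, so it is torsion free. Since $x$ is rational over $K^*$, conjugate places give conjugate submodules. So only finitely many submodules occur.

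Replace $\Phi$ by $\Phi^{p^n}$, as in Proposition \ref{kernel}.2, so that all of them are stable under $T$. By Lemma \ref{sub}, their intersections, and the quotients of these by one another, are motives of balanced modules. Enlarge $K$ so that all of this is defined over $K$, with bases as in Section 2, and replace $S$ by the set of places above it. Write $S=\{v_1,\dots,v_t\}$ with $v_1$ above $v$, and put
$$N_j=M\cap N_{v_1}\cap\dots\cap N_{v_j}\qquad(0\leq j\leq t).$$
The map $\xi$ induces a realization of each $N_j/N_t$. Let $\cR_j\subseteq\cO$ be the $K_0$-algebra generated by the lifts of the elements of $\xi(\Lambda N_j)$.

\smallskip\noindent
{\it Step 2: independence.} We show by descending induction on $j$ that lifts of the images of a $K\{\tau\}$-basis of $\Lambda(N_j/N_t)$ are algebraically independent over $K_0$. This property does not depend on the basis or on the lifts, since two choices differ by an invertible polynomial substitution. It is empty for $j=t$.

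Suppose that it holds for some $j\geq1$. The elements of $\cR_j$ have no polar part at $v_j$. By Theorem \ref{bounded}, $|\cdot|_{v_j,H}$ is trivial on $\cR_j$, hence on the algebraic closure $L$ of its fraction field in $\KK_{v_j}$.

By Lemma \ref{basis} we can extend a basis of $\Lambda(N_j/N_t)$ to a basis of $\Lambda(N_{j-1}/N_t)$, by adding elements of $\Lambda N_{j-1}$ which form a basis of $\Lambda(N_{j-1}/N_j)$. By Proposition \ref{kernel}.2, the images under $\xi_{v_j}$ of the added elements are independent over $\Kb\{\tau\}$. By Theorem \ref{unbounded}, a non constant polynomial over $L$ in their lifts has absolute value greater than $1$. This proves the assertion for $j-1$. It also shows that
\begin{equation}\label{lower}
|Q|_{v_j,H}\geq1\qquad\text{for all non zero }Q\in\cR_{j-1}.
\end{equation}

\smallskip\noindent
{\it Step 3: the quotient.} Let $G\to G'$ be the quotient with motive $N_t$, and $x'$ the image of $x$. The coordinates of $x'$ lie in $K_0$. Since $h(x)$ is not $o(H)$, we have $\dim G'<g$. The preimage of a proper special subgroup of $G'$ is a proper special subgroup of $G$, so the induction hypothesis applies to $x'$. In particular the coordinates of $x'$ are algebraically independent over $K$.

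Complete the coordinates of $G'$ to coordinates of $G$, so that $x=(y,x')$. By Step 2 for $j=0$ and Lemma \ref{basis}, the entries of $y$ are algebraically independent over $K_0$. If $P$ factors through $G'$, we conclude by induction. Otherwise $P(x)$ is a non constant polynomial in $y$ over $K_0$. Then $P(x)\in\cR_0\setminus K_0$, so its height is at least a positive standard multiple of $H$. By \eqref{lower} with $j=1$, we have $\log|P(x)|_v\geq-o(H)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to the balanced case. With the notation of Definition \ref{special}, let $n=\max n_i$. Twist $(G_i,\Phi_i^{p^{n_i}})$ by the $(n-n_i)$-th power of Frobenius. The product $\widetilde G$ of these twists is a balanced module, with eigenvalue $\theta_n$. The Frobenius map $G\to\widetilde G$ is bijective on points and matches the special subgroups. The image of $\Gamma$ lies in a finitely generated submodule, since $\Gamma$ lies in the product of its projections to the $G_i$. Finally $P^{p^n}$ is a polynomial on $\widetilde G$, and defines the same inequality as $P$.

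So let $G$ be balanced. There are countably many translates of proper special subgroups. If the theorem fails, choose for each $n$ a solution $x_n\in\Gamma$ of the inequality outside the first $n$ of them. The point $(x_n)_n\in\Gamma^*$ contradicts Theorem \ref{generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ML}]
We may enlarge $K$ and $\Gamma$, and assume as above that $G$ is balanced. We use induction on $g$. The cases $X=G$ and $X=\emptyset$ are trivial. Otherwise apply Theorem \ref{main} to a non constant polynomial vanishing on $X$. It shows that $X\cap\Gamma$ lies in finitely many cosets $\gamma_j+G_j$, with $\gamma_j\in\Gamma$ and $G_j$ proper and special. By Lemma \ref{sub}, $G_j$ is a balanced module for some $\Phi^{p^n}$. The group $\Gamma\cap G_j$ is finitely generated over $\Fp[\Phi^{p^n}]$, and the special subgroups of $G_j$ are special in $G$. We conclude by applying the induction hypothesis to $(X-\gamma_j)\cap G_j$.
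\end{proof}

\begin{remark}
Let $G$ be balanced and suppose that $d\Phi^{p^k}$ is scalar, as is the case when $p^k\geq g$. Then every special subgroup $G'$ is stable under $\Phi^{p^k}$. Indeed, $\Phi$ and its powers have the same formal exponential. By functoriality of the exponential, the formal completion of $G'$ is $\exp_G(\operatorname{Lie}G')$, and scalars preserve $\operatorname{Lie}G'$. In particular, if $d\Phi$ is scalar, Theorem \ref{ML} holds with $\Phi$-stable subgroups, as Denis formulated it.
\end{remark}

\begin{remark}\label{examples}
Both modifications in Definition \ref{special} are needed. The following examples are adapted from \cite{Dem} and \cite{BNS}, where they are used for torsion points.
\begin{enumerate}[1.]
\item Let $p=2$ and $\Phi(x,y)=(\theta x+y,\ \theta y+x^2)$, the tensor square of the Carlitz module. The line $x=0$ is stable under $\Phi^2$ but not under $\Phi$. It contains infinitely many points of the submodule generated by any of its points of infinite order.
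\item Let $\Phi_1=(\theta^{1/p}+\tau)^p$ and $\Phi_2=\theta+\tau$, of weights $1/p$ and $1$. Then $\tau\Phi_1=\Phi_2^p\tau$. So the curve $y=x^p$ is stable under $\Psi=(\Phi_1,\Phi_2^p)$, and under no power of $(\Phi_1,\Phi_2)$. If $x_0$ has infinite order, the curve contains infinitely many points of $\Fp[\Phi_1]x_0\times\Fp[\Phi_2]x_0^p$.
\end{enumerate}
\end{remark}

\begin{corr}[Integral points]\label{integral}
Let $G$, $\Gamma$ and $P$ be as in Theorem \ref{main}, and let $S$ be a finite non empty set of places of $K$. The points $x\in\Gamma$ for which $P(x)$ is an $S$-unit lie in a finite union of translates of proper special subgroups. In particular they are not Zariski dense.
\end{corr}
\begin{proof}
If $P(x)$ is an $S$-unit, then $h(P(x))=\sum_{v\in S}\log^+|1/P(x)|_v$. So $x$ satisfies the inequality of Theorem \ref{main} with $\varepsilon=1/|S|$ for some $v\in S$.
\end{proof}

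\end{document}
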